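\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{N-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Av}{Av}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}

\title{The log-log law and its corrections for the mass critical inhomogeneous NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We study blow-up for the inhomogeneous nonlinear Schr\"odinger (INLS) equation in $\R^N$
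$$
i\partial_tu+\Delta u+k(x)|x|^{-b}|u|^{\frac{4-2b}{N}}u=0 .
$$
For all $N\ge1$ and $0<b<\min\{2,N\}$ we construct an open set of $H^1$ data, with masses arbitrarily close to the threshold, whose solutions blow up with the log-log rate. We also determine the next two terms of the rate, with explicit constants. No spectral assumption or numerical computation is used. The three-term expansion also holds for even solutions of the classical equation $b=0$, for which it had been predicted by formal asymptotics.
\end{abstract}

\section{Introduction}
This paper concerns the blow-up rate in the initial value problem (IVP) for the inhomogeneous nonlinear Schr\"odinger (INLS) equation
\begin{equation}\label{PVI}
\begin{cases}
i\partial_tu+\Delta u+k(x)|x|^{-b}|u|^{p-1}u=0,\quad x\in\R^N,\ t>0,\\
u(0)=u_0\in H^1(\R^N),
\end{cases}
\qquad p=1+\frac{4-2b}{N},
\end{equation}
where $N\ge1$ and $0<b<\min\{2,N\}$. The equation describes the self-focusing of a beam in a medium whose nonlinear response varies in space. The only condition imposed on the real function $k\in C^1(\R^N)$ is
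\begin{itemize}
\item[(\emph{H})] $k$ and $\nabla k$ are bounded, and $k(0)>0$.
\end{itemize}
Under this condition \eqref{PVI} is locally well-posed in $H^1$, see Genoud-Stuart \cite[Appendix K]{GS08} and Cardoso-Farah \cite{CF24}. If the maximal time $T$ is finite, then $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\uparrow T$. The mass $\|u\|_{L^2}^2$ is conserved, and so is the energy
$$
E[u]=\frac12\int|\nabla u|^2\,dx-\frac1{p+1}\int k(x)|x|^{-b}|u|^{p+1}\,dx .
$$
Let $Q$ be the ground state, that is, the positive, radial and decreasing $H^1$ solution of
$$
\Delta Q-Q+k(0)|x|^{-b}Q^p=0,\qquad\text{and set}\quad c_Q=\lim_{|x|\to\infty}|x|^{\frac{N-1}2}e^{|x|}Q(x)\in(0,\infty).
$$

When $k$ is constant, Genoud \cite{Ge12} showed that $\|Q\|_{L^2}$ is the threshold for global existence. Combet-Genoud \cite{CG16} classified the blow-up solutions at the threshold, whose rate is $(T-t)^{-1}$, and global threshold solutions were recently studied by Liu \cite{Liu}. Cardoso-Farah \cite{CF22} proved that negative energy implies blow-up. For variable $k$, Cardoso-Farah \cite{CF24} obtained global existence below $\|Q\|_{L^2}$ and studied minimal mass blow-up. They also found blow-up solutions slightly above the threshold when $x\cdot\nabla k$ is bounded and satisfies a sign condition. These last solutions come from a virial argument, which does not describe the singularity. To our knowledge, the rate of stable blow-up is not known for any $b>0$.

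For $b=0$ and $k\equiv1$ the question has a long history. Fraiman \cite{Fr85} and Landman-Papanicolaou-Sulem-Sulem \cite{LPSS} predicted that the solution collapses at a scale $\lambda(t)$ given by the log-log law
\begin{equation}\label{loglog}
\lambda(t)^2\sim\frac{2\pi(T-t)}{\log|\log(T-t)|}.
\end{equation}
The prediction comes from the reduced equation for $a=-\lambda\lambda_t$,
\begin{equation}\label{reduced}
\frac{d(a^2)}{ds}=-c_*e^{-\pi/a},\qquad \frac{ds}{dt}=\frac1{\lambda^2},\qquad c_*=\frac{8|\Sp|\,c_Q^2}{\||x|Q\|_{L^2}^2},
\end{equation}
which expresses the loss of mass from the core by tunneling (see Fibich \cite[Chapters 17--18]{Fi15}). The law \eqref{loglog} is only the first term of a very slowly converging expansion, and its corrections have been studied formally by Malkin \cite{Ma93} and Lushnikov-Dyachenko-Vladimirova \cite{LDV}.

Perelman \cite{Pe01} constructed even log-log solutions for $N=1$ by means of effective equations of this type. Merle-Rapha\"el \cite{MR04,MR05,MR06} proved \eqref{loglog} for all negative energy data slightly above the threshold. Their proof needs a spectral property, which is proved in \cite{MR05} for $N=1$ and was checked numerically for $N\le10$ by Fibich-Merle-Rapha\"el \cite{FMR} and Yang-Roudenko-Zhao \cite{YRZ}. It determines the right hand side of \eqref{reduced} up to a factor $e^{o(1)/a}$, which gives the leading term \eqref{loglog} only. For radial solutions of arbitrary mass, Kwak-Kwon \cite{KK} recently proved an averaged one-sided log-log bound. The exact tunneling constant appears in the work of Bahri-Martel-Rapha\"el \cite{BMR} on stationary self-similar profiles of slightly supercritical equations.

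Our main result gives stable log-log blow-up for \eqref{PVI} in the whole range of $N$ and $b$, together with the two corrections that follow from \eqref{reduced}.

\begin{thm}\label{Thm1}
Assume (H). There is a nonempty open set $\mathcal O\subset H^1(\R^N)$ such that, for every $u_0\in\mathcal O$, the solution of the IVP \eqref{PVI} blows up at a finite time $T$ and, with $\tau=|\log(T-t)|$,
\begin{equation}\label{law}
2\pi(T-t)\frac{\|\nabla u(t)\|_{L^2}^2}{\|\nabla Q\|_{L^2}^2}
=\log\tau+4\log\log\tau+\log\left(\frac{2|\Sp|\,c_Q^2}{\pi^3\||x|Q\|_{L^2}^2}\right)+o(1),\quad\text{as }t\uparrow T.
\end{equation}
Moreover, there are $\lambda(t)>0$ and $\gamma(t)\in\R$ such that $\lambda^{N/2}e^{-i\gamma}u(t,\lambda\,\cdot)\to Q$ in $\dot H^1\cap L^2_{\rm loc}$.
\end{thm}

Thus the expansion does not depend on the initial datum or on the shape of $k$. The same holds for the mass left near the singular point.

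\begin{thm}\label{Thm2}
Assume (H) and let $u_0\in\mathcal O$. Then $|u(t)|^2\rightharpoonup\|Q\|_{L^2}^2\delta_0+\mu_*$ as $t\uparrow T$, where $\mu_*$ is a nonnegative measure with
$$
\lim_{R\to0}\ (\log|\log R|)^2\,\mu_*(\{|x|\le R\})=\frac{\pi^2}4\||x|Q\|_{L^2}^2 .
$$
\end{thm}

For $b=0$, two-sided bounds of this order are due to Merle-Rapha\"el \cite{MR05b}. The next result shows that the threshold of \cite[Theorem 1.1]{CF24} is sharp for every $k$ satisfying (\emph{H}), so the conditions on $x\cdot\nabla k$ in \cite[Theorem 1.3]{CF24} can be removed.

\begin{thm}\label{Thm3}
Assume (H). There is $m_0>0$ such that, for all $M_0\in(0,m_0)$ and $E_0\in\R$, the set $\mathcal O$ contains a radial, compactly supported function with mass $\|Q\|_{L^2}^2+M_0$ and energy $E_0$.
\end{thm}

The assumption $b>0$ is used only to exclude translations, and evenness serves the same purpose.

\begin{thm}\label{Thm4}
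Let $b=0$.
\begin{itemize}
\item[(i)] If $k$ is even, Theorems \ref{Thm1}--\ref{Thm3} hold for every $N\ge1$ in the space of even $H^1$ functions.
\item[(ii)] Let $k\equiv1$ and suppose that the spectral property of \cite{MR05} holds in dimension $N$. Then \eqref{law} holds for every even $u_0\in H^1$ with negative energy and mass sufficiently close to $\|Q\|_{L^2}^2$.
\end{itemize}
\end{thm}

We have not found \eqref{law} proved in the literature, even for the cubic equation in the plane. For $b>0$ we do not prove the analogue of (ii). Whether all negative energy solutions near the threshold enter $\mathcal O$ remains open.

The proof has two main ingredients. The first is a monotonicity formula. Like the Lyapunov functional of \cite{MR06}, it combines the energy, a localized virial and a localized mass. Here, however, the weights are read off from the exact outgoing solution $Z$ of the linear self-similar equation. If $w$ denotes the rescaled solution, the quadratic part of the functional outside the core is $\int|Z\nabla(w/Z)|^2$. Its derivative is a negative square, up to an error much smaller than the mass flux (Lemma \ref{Mono}). This identifies the flux with its exact constant. The second ingredient replaces the spectral property. The linearized equation may have internal modes, but none of them decays as fast as $Q$ (Lemma \ref{NoFast}). A perturbation that stayed in the core would therefore have a tail forbidden by the monotonicity formula. We make this precise by a compactness and rigidity argument in the spirit of Martel-Merle \cite{MM00}.

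In Sect. \ref{Not} we fix the notation and study the linearized operator. Sect. \ref{Prof} constructs the profiles and the outgoing wave. The monotonicity formula and the mass flux are the subject of Sect. \ref{SecMono}, and the decay of the remainder is proved in Sect. \ref{SecDecay}. The four theorems are proved in Sect. \ref{SecProofs}.

\section{Notation and preliminary results}\label{Not}

Multiplying $u$ by a constant, we assume $k(0)=1$. From now on $0\le b<\min\{2,N\}$, and all functions are even if $b=0$. Constants in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $N$, $b$ and $k$. For $y\in\R^N$ we write
$$
r=|y|,\quad \hat y=\frac yr,\quad \jr=(1+r^2)^{1/2},\quad n=\frac{N-1}r,\quad \Lambda=\frac N2+y\cdot\nabla,\quad j_v=\im(\bar v\,\partial_rv).
$$
A prime denotes $d/dr$ and $\nabla_\perp$ is the angular gradient. We set $(v,w)=\re\int v\bar w$ and $f(z)=|z|^{p-1}z$, and $E_1$ denotes the energy with $k\equiv1$. If $N=1$, then $|\mathbb S^0|=2$, radial means even, and the spherical harmonics of degrees $0$ and $1$ are $1$ and $\hat y$.

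The Sobolev and Gagliardo-Nirenberg inequalities, together with scaling, give
\begin{align}
\int_\Omega r^{-b}|v|^{p-1}|h|^2&\lesssim\|v\|_{H^1(\Omega)}^{p-1}\|h\|_{H^1(\Omega)}^2,\label{Sob}\\
\int_{R<r<2R}r^{-b}|v|^{p+1}&\lesssim\|v\|_{L^2(R<r<2R)}^{p-1}\int_{R<r<2R}\big(|\nabla|v||^2+r^{-2}|v|^2\big).\label{GNd}
\end{align}
Here $R>0$, and $\Omega$ is any ball or annulus centered at the origin of width at least one. We also use the local mass identity $\frac d{dt}\int\varphi|u|^2=2\im\int\bar u\nabla\varphi\cdot\nabla u$ and the localized virial identity. If the vector field $\psi(r)\hat y$ is smooth and bounded with its derivatives, then $H^1$ solutions of \eqref{PVI} satisfy
\begin{equation}\label{virial}
\frac d{dt}\int\psi j_u=\mathcal V_\psi(u)+\frac1{p+1}\int\Big(2\psi\,\partial_r(kr^{-b})-(p-1)\dv(\psi\hat y)\,kr^{-b}\Big)|u|^{p+1},
\end{equation}
where
$$
\mathcal V_\psi(u)=\int2\psi'|\partial_ru|^2+\frac{2\psi}r|\nabla_\perp u|^2-\frac12\Delta\dv(\psi\hat y)\,|u|^2 .
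$$

The ground state is continuous, $Q'=O(r^{1-b})$ and $Q''=O(r^{-b})$ near the origin, and $Q'/Q\to-1$ at infinity. In particular $\Lambda Q\in H^1$. By the sharp Gagliardo-Nirenberg inequality \cite{Ge12}, $Q$ minimizes $E_1$ among functions of the same mass. Set
$$
L_+=-\Delta+1-pr^{-b}Q^{p-1},\qquad L_-=-\Delta+1-r^{-b}Q^{p-1},\qquad L(v_1+iv_2)=L_+v_1+iL_-v_2 .
$$
We have $L_-Q=0$, $L_+\Lambda Q=-2Q$ and $L_-(r^2Q)=-4\Lambda Q$. Since $Q>0$, the operator $L_-$ is nonnegative with kernel $\R Q$. The minimizing property gives
\begin{equation}\label{Lpos}
(L_+v,v)\ge0\quad\text{for all real }v\in H^1\text{ with }(v,Q)=0.
\end{equation}
The next lemma is classical for $b=0$, see Weinstein \cite{We85} and Chang-Gustafson-Nakanishi-Tsai \cite{CGNT}. We recall the argument.

\begin{lemma}\label{Lin}
The operator $L_+:H^1\to H^{-1}$ is invertible. Let $\rho=L_+^{-1}(r^2Q)$ and
$$
\cN=\operatorname{span}_\R\{iQ,\Lambda Q,ir^2Q,\rho\},\qquad
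\cX=\{v\in H^1:(v,Q)=(v,r^2Q)=(v,i\Lambda Q)=(v,i\rho)=0\}.
$$
Then $H^1=\cX\oplus\cN$, and $(Lv,\phi)=0$ for $v\in\cX$, $\phi\in\cN$. Moreover, $(Lv,v)\gtrsim\|v\|_{H^1}^2$ on $\cX\oplus\R\,ir^2Q$.
\end{lemma}

\begin{proof}
Since $L_+$ is a compact perturbation of $1-\Delta$, it suffices to show that its kernel is trivial. For $b=0$ the kernel on all of $H^1$ is spanned by the odd functions $\partial_jQ$, so let $b>0$.

By \eqref{Lpos}, $L_+$ is nonnegative on spherical harmonics of degree one, hence positive on higher degrees. A kernel element of degree one minimizes the form, so its radial profile $v$ has one sign, and $v=O(r)$, $v'=O(1)$ at the origin. The radial operator of degree one maps $Q'$ to $-br^{-b-1}Q^p$. Green's formula, whose boundary term at the origin is $O(r^{N-b})$, gives $\int_0^\infty vQ^pr^{N-b-2}dr=0$. Hence $v=0$.

Let $v\ne0$ be a radial kernel element. Suppose that it has at least three nodal intervals. A nontrivial combination $z$ of its restrictions to the first two is orthogonal to $Q$ and satisfies $(L_+z,z)=0$. By \eqref{Lpos}, $L_+z=cQ$. As $z$ vanishes for large $r$, we get $c=0$ and then $z=0$, which is absurd. So $v$ changes sign at most once. But $v$ is orthogonal to $Q=-\frac12L_+\Lambda Q$ and to $r^{-b}Q^p=-\frac1{p-1}L_+Q$, and $r^{-b}Q^{p-1}$ is strictly decreasing. This is impossible.

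The direct sum follows from
\begin{equation}\label{pair}
(\Lambda Q,Q)=0,\qquad(\Lambda Q,r^2Q)=-\|rQ\|_{L^2}^2,\qquad(\rho,Q)=\tfrac12\|rQ\|_{L^2}^2,
\end{equation}
and the orthogonality from $L\cN\subset i\cN$. On $\cX$ the form $(Lv,v)$ is nonnegative, and a null vector belongs to $\R\Lambda Q+\R\,iQ$, so it vanishes. The form differs from $\|v\|_{H^1}^2$ by a weakly continuous one, so it is coercive on $\cX$. Finally, $(L_-(r^2Q),r^2Q)=4\|rQ\|_{L^2}^2>0$.
\end{proof}

The following lemma contains all the spectral information we need. Sign arguments of this kind were used by Perelman \cite{Pe01} to exclude embedded eigenvalues when $N=1$. Passing to the gradient of the phase, as we do in the radial case, is related to the factorization in \cite{CGNT} and to the recent work of Kim \cite{Kim} on embedded eigenvalues for $b=0$.

\begin{lemma}\label{NoFast}
Let $\omega>0$ and $\kappa>0$ with $\kappa^2>1-\omega$. If real functions $v_\pm\in H^1$ satisfy
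$$
L_+v_+=\omega v_-,\qquad L_-v_-=\omega v_+,\qquad e^{\kappa r}v_\pm\in L^2,
$$
then $v_+=v_-=0$.
\end{lemma}

\begin{proof}
Otherwise the projection on some spherical harmonic, of degree $\ell$, is nonzero. We keep the notation $v_\pm$ for the radial profiles. The functions $v_++v_-$, $v_+-v_-$ and their derivatives solve a first order linear system whose matrix converges as $r\to\infty$. The limit has the eigenvalues $\pm\sqrt{1-\omega}$, attached to $v_++v_-$, and $\pm\sqrt{1+\omega}$, attached to $v_+-v_-$. By Perron's theorem \cite[Chapter X, \S11]{Ha}, the exponential rate of a nonzero solution is the real part of an eigenvalue, and its direction approaches the corresponding spectral subspace. The decay assumption leaves only $-\sqrt{1+\omega}$. Therefore
\begin{equation}\label{asy}
v_+v_-<0\ \text{ for large }r,\qquad v_-'/v_-\to-\sqrt{1+\omega}<-1 .
\end{equation}

Let $\ell\ge1$, and let $r_0$ be the last zero of $v_+v_-$, or $r_0=0$ if there is none. For at least one choice of sign, the product $z$ of $v_\pm\mathbf 1_{r>r_0}$ with the spherical harmonic belongs to $H^1$. Then $(L_\pm z,z)$ is a positive multiple of $\int_{r_0}^\infty v_+v_-r^{N-1}dr<0$. This contradicts \eqref{Lpos} or $L_-\ge0$.

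Let $\ell=0$ and $h=r^{-1}(v_-/Q)'$. We have
$$
(r^NQ^2h)'=-\omega r^{N-1}Qv_+,\qquad (r^NQ^2)'=2r^{N-1}Q\Lambda Q .
$$
Since $v_+$ is continuous, by elliptic regularity, and orthogonal to $Q$, the first identity shows that $h$ is continuous on $[0,\infty)$. By \eqref{asy}, $h\to0$ at infinity and, changing signs if necessary, $h>0$ for large $r$. Let $r_0$ be the last zero of $h$ (or $0$), and let $h$ attain its maximum over $[r_0,\infty)$ at $r_1$. Define $z=(\omega v_++2h(r_1)\Lambda Q)\mathbf 1_{r>r_1}$, so that
$$
r^{N-1}Qz=-\big(r^NQ^2(h-h(r_1))\big)'\quad\text{for }r>r_1 .
$$
Thus $(z,Q)=0$. If $r_1>0$, then $h'(r_1)=0$ and so $z(r_1)=0$. In all cases $z\in H^1$, and
$$
(L_+z,z)=\omega^2(v_-,z)=\omega^2|\Sp|\int_{r_1}^\infty r^{N+1}Q^2\,h\,(h-h(r_1))\,dr<0,
$$
which contradicts \eqref{Lpos}.
\end{proof}

\section{Profiles and outgoing waves}\label{Prof}

Fix
$$
K_1=1+\frac7{p-1}\qquad\text{and an integer}\quad K\ge K_1+12 .
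$$
From here on $a>0$ is a small parameter, and $o(1)$ denotes a quantity that tends to zero as $a\to0$, uniformly in everything else. We fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

The core of the solution is needed only to polynomial accuracy in $a$, so we use a finite expansion as in Rapha\"el-Szeftel \cite{RS11}.

\begin{lemma}\label{Pa}
There are real radial functions $\rho_0=Q,\rho_1,\dots,\rho_K$, with $|\rho_j|+\frac r{\jr}|\rho_j'|\lesssim\jr^{3j}Q$, such that
$$
Q_a=\sum_{j=0}^Ka^{2j}\rho_j,\qquad P_a=\chi(a^{1/3}r)\,e^{-iar^2/4}Q_a,\qquad \Psi_a=\Delta P_a-P_a+ia\Lambda P_a+r^{-b}f(P_a)
$$
have the following properties.
\begin{itemize}
\item[(i)] $|\Psi_a|\lesssim a^{2K}(1+r^{-b})\jr^CQ$ for some $C$, and $|E_1[P_a]|\lesssim a^{2K}$.
\item[(ii)] The functions $P_a$, $\Lambda P_a$, $\partial_aP_a$ are $O(\jr^CQ)$ and converge in $H^1$ to $Q$, $\Lambda Q$, $-\frac i4r^2Q$ as $a\to0$.
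\item[(iii)] $m(a)=\|P_a\|_{L^2}^2$ satisfies $\frac{dm}{da}=(\frac12+o(1))\,a\,\|rQ\|_{L^2}^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $F$ be radial with $|F|\lesssim(1+r^{-b})\jr^lQ$, and let $v=L_+^{-1}F$. Then $v$ is bounded by elliptic regularity. Since $L_+(r^{l+1}Q)\ge r^lQ$ for large $r$, the maximum principle gives $|v|\lesssim\jr^{l+1}Q$. Integrating the equation, we obtain the same bound for $v'$ when $r\ge1$, and $v'=O(r^{1-b})$, $v''=O(r^{-b})$ near the origin. In particular $\Lambda v\in H^1$.

Expanding $\Delta Q_a-Q_a+\frac{a^2r^2}4Q_a+r^{-b}Q_a^p$ in powers of $a^2$, we define $\rho_j$ by
$$
L_+\rho_j=\tfrac14r^2\rho_{j-1}+r^{-b}Q^p\,\mathcal P_j(\rho_1/Q,\dots,\rho_{j-1}/Q),
$$
where the $\mathcal P_j$ are polynomials and $\mathcal P_1=0$. The bounds on $\rho_j$ follow by induction. For $r\le2a^{-1/3}$ we have $Q_a/Q=1+O(a)$, and Taylor's formula gives
\begin{equation}\label{Qaeq}
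\Big|\Delta Q_a-Q_a+\tfrac{a^2r^2}4Q_a+r^{-b}Q_a^p\Big|\lesssim(a^2\jr^3)^{K+1}(1+r^{-b})Q .
\end{equation}
The errors due to the cutoff are supported where $ar^3\ge1$. This proves (ii) and the bound on $\Psi_a$. By scaling, $2E_1[P_a]=(E_1'[P_a],\Lambda P_a)=-(\Psi_a,\Lambda P_a)$, which completes (i). Item (iii) follows from $\rho_1=\rho/4$ and \eqref{pair}.
\end{proof}

Outside the core we use the outgoing solution of $\Delta Z-Z+ia\Lambda Z=0$. It is a constant multiple of the Tricomi function
$$
U\Big(\beta,\frac N2,-\frac{iar^2}2\Big),\qquad\beta=\frac N4+\frac i{2a}.
$$
Write $Z'/Z=\mu-iar/2$, with $\mu=\mu_1+i\mu_2$. Then
\begin{equation}\label{Ric}
\mu'+\mu^2+n\mu=1-\frac{a^2r^2}4,\qquad\text{and in particular}\qquad\mu_2'=-(n+2\mu_1)\mu_2 .
\end{equation}
Hence the flux $J=r^{N-1}|Z|^2\mu_2$ does not depend on $r$. Suppose that $\tilde\mu$ solves the same Riccati equation with an additional term $F$ on the right, and that $\re(\mu+\tilde\mu+n)\le-\frac12$ on $[r,R]$. Subtracting the two equations gives
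\begin{equation}\label{RicComp}
|\mu-\tilde\mu|(r)\le e^{-(R-r)/2}|\mu-\tilde\mu|(R)+\int_r^Re^{-(t-r)/2}|F(t)|\,dt .
\end{equation}

\begin{lemma}\label{Zlem}
The function $Z$ does not vanish. There is $r_*=r_*(N)$ such that, for $a$ small and $r\ge r_*$, the following hold.
\begin{itemize}
\item[(i)] $-C\le\mu_1\le-\frac N{2r}$, $\ 0<\mu_2<\frac{ar}2$, and $\mu_2/r$ is increasing.
\item[(ii)] If $r\ge4/a$, then $\mu_2\approx ar$, $|\mu_1|\lesssim r^{-1}$, $|\mu_1'|\lesssim a^{-1}r^{-2}$ and $|\frac{ar}2-\mu_2|+|r\mu_2'-\mu_2|\lesssim(ar)^{-1}$.
\item[(iii)] If $r\le a^{-1/2}$, then $\mu=-1+O(r^{-1})$ and $\mu_2=(1+O(r^{-1})+o(1))\,e^{2r-\pi/a}$.
\end{itemize}
In particular, $|Z'/Z|\lesssim\langle ar\rangle^{-1}$ for $r\ge r_*$.
\end{lemma}

\begin{proof}
Let $x=ar^2/4$, denote $d/dx$ by a dot, and set $\zeta=e^{ix}U(\beta,\frac N2,-2ix)$, so that $\mu=\zeta'/\zeta$. The function $Y=e^{\pi/(4a)}(2x)^{N/4}\zeta$ solves
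$$
\ddot Y+\Omega Y=0,\qquad\Omega=1-\frac1{ax}-\frac{N(N-4)}{16x^2}.
$$
For fixed $a$ we use the expansion $U(\beta,c,z)\sim z^{-\beta}(1-\beta(\beta-c+1)z^{-1}+\cdots)$, which may be differentiated \cite[\S13.7]{DLMF}. It gives $\im(\bar Y\dot Y)=1$, so $Z\neq0$, and $\varrho:=|Y|^2=1+\frac1{2ax}+O_a(x^{-2})$. With $z=-\dot\varrho$ we have
\begin{equation}\label{muz}
\mu_1=-\frac N{2r}-\frac{xz}{r\varrho},\qquad\mu_2=\frac{ar}{2\varrho},\qquad r\mu_2'-\mu_2=\frac{2xz}\varrho\,\mu_2 .
\end{equation}

We first show that $\varrho$ decreases, a property of the type studied by Hartman \cite{Ha61}. Since $\ddot z+4\Omega z=2\dot\Omega\varrho$, the function $H=\dot z^2+4\Omega z^2-4\dot\Omega\varrho z$ satisfies
$$
\dot H=8\dot\Omega z^2-4\ddot\Omega\varrho z,\qquad H(\infty)=0 .
$$
For $r\ge2$ we have $\dot\Omega>0>\ddot\Omega$, and $z>0$ for large $x$. At the last zero of $z$ in this range we would get $\dot z^2=H<0$. Hence $z>0$, $\varrho>1$ and $H<0$ for all $r\ge2$. This proves (i), except for the lower bound on $\mu_1$.

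If $r\ge4/a$, then $ax\ge4$, $\Omega\ge\frac12$ and $\dot\Omega\le2/(ax^2)$. So $H<0$ gives $z/\varrho\le4/(ax^2)$, then $\log\varrho\le4/(ax)\le1$, and then $|\dot z|\lesssim1/(ax^2)$. Item (ii) follows from \eqref{muz}. By \eqref{Ric} and $\mu_2<ar/2$ we have $\mu_1'\le1-\mu_1^2-n\mu_1$, which is negative where $\mu_1=-C$, for $C$ large. Thus $\mu_1$ cannot reach $-C$ as $r$ decreases from $4/a$ to $2$, and (i) is proved.

Let $\mathsf I$, $\mathsf K$ be the modified Bessel functions of order $\frac N2-1$. The logarithmic derivative $\mu^0=-1+O(r^{-1})$ of $r^{1-N/2}\mathsf K(r)$ solves \eqref{Ric} with $a=0$. Choose $r_*\ge2$ such that $\mu^0+n\le-\frac12$ for $r\ge r_*$. Then \eqref{RicComp} with $R=4/a$ gives
\begin{equation}\label{mumu0}
\mu=\mu^0+O(a^2r^2),\qquad r_*\le r\le a^{-1/2}.
\end{equation}
Let $\zeta_0=e^{ix}M(\beta,\frac N2,-2ix)$, where $M$ is Kummer's function. The Wronskian of $M(\beta,c,z)$ and $U(\beta,c,z)$ is $-\Gamma(c)z^{-c}e^z/\Gamma(\beta)$, see \cite[\S13.2]{DLMF}. So $|\zeta||\zeta_0'-\mu\zeta_0|=ar\,\Gamma(\frac N2)(2x)^{-N/2}/|\Gamma(\beta)|$ and, by \eqref{muz},
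$$
\mu_2=\frac{e^{-\pi/(2a)}|\Gamma(\beta)|^2(2x)^{N/2}}{2ar\,\Gamma(N/2)^2}\,|\zeta_0'-\mu\zeta_0|^2 .
$$
As $a\to0$ we have $\zeta_0\to\Gamma(\frac N2)(r/2)^{1-N/2}\,\mathsf I(r)$ in $C^1_{\rm loc}$, and $|\Gamma(\beta)|^2\sim2\pi(2a)^{1-N/2}e^{-\pi/(2a)}$ by Stirling's formula. Using $\mathsf I'\mathsf K-\mathsf I\mathsf K'=1/r$, we obtain
$$
\mu_2=(1+o(1))\frac{\pi e^{-\pi/a}}{2r\,\mathsf K(r)^2}\quad\text{at }r=r_* .
$$
By \eqref{Ric} and \eqref{mumu0}, $r\mathsf K^2\mu_2$ has logarithmic derivative $O(a^2r^2)$, so this formula holds uniformly up to $r=a^{-1/2}$. Since $2r\mathsf K^2=\pi e^{-2r}(1+O(r^{-1}))$, (iii) follows.
\end{proof}

We match the two profiles at a logarithmic distance from the origin. Set
$$
R_1=K_1\log(1/a),\qquad\Sigma=\{R_1-1<r<R_1\},
$$
and normalize $Z$ by $Z(R_1)=P_a(R_1)$.

\begin{coro}\label{Match}
We have $J=(c_Q^2+o(1))e^{-\pi/a}$. On $\Sigma$,
$$
r^{N-1}|Z|^2\approx a^{2K_1},\qquad|P_a/Z-1|+|\nabla(P_a/Z)|\lesssim a^7 .
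$$
\end{coro}

\begin{proof}
The first two claims follow from $R_1^{N-1}|P_a(R_1)|^2=(c_Q^2+o(1))e^{-2R_1}$ and Lemma \ref{Zlem}. By \eqref{Qaeq}, on $[R_1-1,a^{-1/3}]$ the function $\tilde\mu=Q_a'/Q_a=-1+o(1)$ solves \eqref{Ric} with an error $O(e^{-(p-1)r}+a^K)=O(a^7)$. By \eqref{RicComp}, the logarithmic derivative $\tilde\mu-\mu$ of $P_a/Z$ is $O(a^7)$ on $\Sigma$.
\end{proof}

\section{Monotonicity and mass flux}\label{SecMono}

Let $m_*>0$ be a small constant, depending only on $N$, $b$ and $k$, and set
$$
\|\eps\|_a^2=\int|\nabla\eps|^2+\langle ar\rangle^{-2}|\eps|^2 .
$$
We consider decompositions
\begin{equation}\label{decomp}
w:=\lambda^{N/2}e^{-i\gamma}u(\lambda\,\cdot)=P_\alpha+\eps,\qquad(\eps,r^2Q)=(\eps,i\Lambda Q)=(\eps,i\rho)=0 .
\end{equation}
We say that $u\in H^1$ is \emph{$a$-admissible} if it has such a decomposition with $\alpha=a$ and
\begin{equation}\label{adm}
\|\eps\|_a<a^K,\qquad\lambda+\lambda^2|E[u]|<e^{-4/a},\qquad\|u\|_{L^2}^2<\|Q\|_{L^2}^2+m_* .
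\end{equation}
By \eqref{pair} and Lemma \ref{Pa}-(ii), the Jacobian of the three conditions in \eqref{decomp} with respect to $(\log\lambda,\gamma,\alpha)$ is close to a fixed invertible matrix when $\alpha$ and $\|\eps\|_\alpha$ are small. By the implicit function theorem, the decomposition persists under small $H^1$ perturbations, and its parameters are $C^1$ functions of time along a solution.

In this section and the next, $u_0$ is $a$-admissible. The number $a=\alpha(0)$ stays fixed, while $\alpha$ varies. We use the time $s=\int_0^t\lambda^{-2}dt'$ and set
$$
\nu=a^K,\qquad S=\frac{\nu^2}{a^4J},\qquad B=\{r<a^{-1/2}\},\qquad k_\lambda(y)=k(\lambda y).
$$
Note that $S\ge e^{3/a}$. We work on an interval $[0,s^*]\subset[0,S]$ on which
\begin{equation}\label{boot}
|\alpha-a|+\|\eps\|_a\le a^{-2}\nu,\qquad\lambda\le2\lambda(0).
\end{equation}
Proposition \ref{Step} will show that one can take $s^*=S$. By \eqref{boot} and mass conservation, $w$ is bounded in $H^1$ and
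\begin{equation}\label{extmass}
\|w\|_{L^2(B^c)}^2\le2m_* .
\end{equation}
The remainder solves
\begin{equation}\label{epseq}
i\eps_s+\Delta\eps-\gamma_s\eps-i\frac{\lambda_s}\lambda\Lambda\eps+k_\lambda r^{-b}\big(f(P_\alpha+\eps)-f(P_\alpha)\big)=G,
\end{equation}
where
$$
G=(\gamma_s-1)P_\alpha+i\Big(\frac{\lambda_s}\lambda+\alpha\Big)\Lambda P_\alpha-i\alpha_s\partial_\alpha P_\alpha-\Psi_\alpha-(k_\lambda-1)r^{-b}f(P_\alpha).
$$
Since $f'$ is locally H\"older continuous, $P_\alpha\to Q$ in $H^1$ and $k_\lambda=1+O(e^{-1/a})$ on $B$, \eqref{Sob} gives
\begin{equation}\label{linz}
k_\lambda r^{-b}\big(f(P_\alpha+\eps)-f(P_\alpha)\big)=r^{-b}f'(Q)\eps+o(\|\eps\|_{H^1(B)})\quad\text{in the dual of }H^1(B).
\end{equation}

\begin{lemma}\label{Mod}
We have $|(\eps,Q)|+|\frac{\lambda_s}\lambda+\alpha|+|\gamma_s-1|+|\alpha_s|=o(\nu+\|\eps\|_{H^1(B)})$.
\end{lemma}

\begin{proof}
All test functions below decay exponentially, so integrals over $B^c$ are $o(\nu)$. Expanding the energy around $P_\alpha$,
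$$
\lambda^2E[u_0]=E_1[P_\alpha]-(P_\alpha-i\alpha\Lambda P_\alpha+\Psi_\alpha,\eps)+O(\lambda+\|\eps\|_a^2).
$$
This gives the bound on $(\eps,Q)$. Next we pair \eqref{epseq} with $\phi=ir^2Q,\Lambda Q,\rho$. We have $(i\eps_s,\phi)=0$ by \eqref{decomp}, while $(L\eps,\phi)=(\eps,L\phi)$ equals $0$ or $-2(\eps,Q)$. By \eqref{linz}, we obtain a linear system for the three remaining quantities with right hand side $o(\nu+\|\eps\|_{H^1(B)})$. Its matrix converges to an invertible one by \eqref{pair}.
\end{proof}

We now introduce the weights
$$
\vartheta=\chi(R_1+1-r),\qquad d=\vartheta\mu_2,\qquad\psi=\frac{ar}2-d,\qquad g=1-2d\psi,
$$
and the functional
$$
\mathcal F(s)=2\lambda^2E[u_0]+2\int\psi j_w+\int g|w|^2 .
$$
For $r\ge R_1$ we have $Z'/Z=\mu_1-i\psi$, and \eqref{Ric} gives $g=\dv(\mu_1\hat y)+\mu_1^2+\psi^2$. Therefore
\begin{equation}\label{square}
\int|\nabla v|^2+2\psi j_v+g|v|^2=\int|Z\nabla(v/Z)|^2\quad\text{if }v\in H^1\text{ vanishes for }r\le R_1 .
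\end{equation}
By Lemma \ref{Zlem}, we also have $d=O(e^{-1/a})$ on $B$ and
\begin{equation}\label{psig}
0\le\psi\lesssim\langle ar\rangle^{-1},\qquad|g|\lesssim\langle ar\rangle^{-2},\qquad d'\ge0 .
\end{equation}

\begin{lemma}\label{Coer}
Let $\mathcal F_0=2E_1[P_a]+\int ar\,j_{P_a}+\|P_a\|_{L^2}^2$. Then
$$
c\big(|\alpha-a|^2+\|\eps\|_{H^1(B)}^2+a^2\|\eps\|_a^2\big)-o(\nu^2)\le\mathcal F-\mathcal F_0\le C\big(|\alpha-a|^2+\|\eps\|_a^2\big)+o(\nu^2).
$$
\end{lemma}

\begin{proof}
Let $v=w-P_a=v_1+iv_2$. We express $\lambda^2E[u_0]$ in terms of $w$ and expand $\mathcal F$ around $P_a$. The linear term is $-2(\Psi_a,v)+O(e^{-1/(2a)})=o(\nu^2)$. Arguing as for \eqref{linz},
\begin{align*}
\mathcal F-\mathcal F_0={}&\int|\nabla v|^2+2\psi j_v+g|v|^2-r^{-b}Q^{p-1}(pv_1^2+v_2^2)\\
&+o\big(\nu^2+\|v\|_{H^1(B)}^2\big)+O\Big(\int_{B^c}r^{-b}|v|^{p+1}\Big).
\end{align*}
The upper bound follows from \eqref{psig} and the Gagliardo-Nirenberg inequality.

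For the lower bound take radial cutoffs with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_i|\lesssim a^{1/2}$, such that $\chi_1=1$ for $r\le\frac14a^{-1/2}$ and $\chi_2=1$ for $r\ge\frac12a^{-1/2}$. Note that $z:=\chi_2v=\chi_2\eps$. By \eqref{square}, the first integral above equals
$$
(L\chi_1v,\chi_1v)+\mathcal H+o\big(\nu^2+\|v\|_{H^1(B)}^2\big),\qquad\mathcal H=\int|Z\nabla(z/Z)|^2 .
$$
We have $\chi_1v=\chi_1\eps+(\alpha-a)(-\frac i4r^2Q+o(1))$ in $H^1$. By Lemma \ref{Mod}, $\chi_1\eps$ is within $o(\nu+\|\eps\|_{H^1(B)})$ of $\cX$. So, up to the same errors, Lemma \ref{Lin} shows that $(L\chi_1v,\chi_1v)$ controls $\|\chi_1\eps\|_{H^1}^2+|\alpha-a|^2$.

Next, $\re(\bar z\,Z\partial_r(z/Z))=\frac12\partial_r|z|^2-\mu_1|z|^2$. We integrate this identity over $\R^N$ with the weight $1/r$, using $\mu_1\le-N/(2r)$. We also integrate it over $B$, using $\mu_1=-1+o(1)$ on $B\cap\operatorname{supp}z$. By the Cauchy-Schwarz inequality, $\|z/r\|_{L^2}^2+\|z\|_{L^2(B)}^2\lesssim\mathcal H$. Since $|Z'/Z|\lesssim\langle ar\rangle^{-1}$, it follows that
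$$
\|z\|_{H^1(B)}^2+a^2\|z\|_a^2\lesssim\mathcal H .
$$
For $r\ge4/a$ we have $|\nabla|z||\le|Z\nabla(z/Z)|+C|z|/r$. Using \eqref{Sob} for $r<4/a$, and \eqref{GNd} with \eqref{extmass} for $r>4/a$, we get
$$
\int_{B^c}r^{-b}|v|^{p+1}\lesssim(a^{-2}\nu)^{p+1}+m_*^{(p-1)/2}\mathcal H .
$$
The first term is $o(\nu^2)$ because $(K-2)(p-1)>4$. The second is absorbed if $m_*$ is small.
\end{proof}

The next lemma is the central estimate of the paper. Set
$$
q=\frac wZ,\qquad\cD(s)=\int_{r>R_1}\frac{\mu_2}r|Z\nabla q|^2=J\int_{r>R_1}r^{-N}|\nabla q|^2 .
$$
By Corollary \ref{Match}, \eqref{boot} and $K-2-K_1\ge7$,
\begin{equation}\label{zone}
\int_\Sigma\big(|q-1|^2+|\nabla q|^2\big)r^{1-N}\lesssim a^{14}.
\end{equation}
On each ray we have Hardy's inequality $\int_{R_1}^\infty|q-q(R_1)|^2r^{-3}dr\le\int_{R_1}^\infty|\partial_rq|^2r^{-1}dr$. Together with \eqref{zone} it yields
\begin{equation}\label{Hardy}
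\int_{r>R_1-1}\frac{\mu_2}r\big(|Z\nabla q|^2+r^{-2}|w-Z|^2\big)\lesssim\cD+a^{14}J .
\end{equation}
Since $|Z'/Z|\lesssim(ar)^{-1}$, we also get
\begin{equation}\label{Hardy2}
\int_{r>R_1-1}\frac{\mu_2}r\big(|\nabla w|^2+r^{-2}|w|^2\big)\lesssim a^{-2}(\cD+J).
\end{equation}

\begin{lemma}\label{Mono}
We have $\dfrac{d\mathcal F}{ds}\le-\cD+Ca^6J$.
\end{lemma}

\begin{proof}
Let $\delta=\lambda_s/\lambda+a$, which is $O(a^{K-2})$ by Lemma \ref{Mod} and \eqref{boot}. For fixed $a$, the expansion of $U$ at infinity shows that the weights can be used in the mass and virial identities. In \eqref{virial} we keep the term containing $\nabla k$ as it is, and in the other terms we split $\psi=ar/2-d$. The part $ar/2$ contributes $4a\lambda^2E[u_0]$ to $d\mathcal F/ds$. We find
\begin{equation}\label{dF}
\frac{d\mathcal F}{ds}=-2\mathcal V_d(w)+2\int\big(a(d-rd')+g'\big)j_w+a\int rg'|w|^2+I_1+I_2+I_3,
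\end{equation}
where
\begin{gather*}
I_1=4\delta\lambda^2E[u_0]+\frac4{p+1}\int\psi\,(\partial_rk_\lambda)\,r^{-b}|w|^{p+1},\qquad|I_2|\lesssim\int\Big(d'+\frac dr\Big)r^{-b}|w|^{p+1},\\
I_3=-\delta\int\big(2(d-rd')j_w+rg'|w|^2\big).
\end{gather*}

\emph{The quadratic terms.} Since $a(d-rd')+g'=-4d'\psi$, we can complete the square. After an integration by parts, the first three terms in \eqref{dF} equal
\begin{equation}\label{neg}
-4\int\Big(d'\,|\partial_rw-(\mu_1-i\psi)w|^2+\frac dr|\nabla_\perp w|^2\Big)+\int h|w|^2,
\end{equation}
where
$$
h=\Delta\dv(d\hat y)+4\dv(d'\mu_1\hat y)+4d'\mu_1^2-a^2rd+4d^2d' .
$$
Put $d_1=\vartheta'\mu_2$. From \eqref{Ric},
$$
d'=d_1-(n+2\mu_1)d,\qquad\mu_1''=-\frac{a^2r}2+2\mu_2\mu_2'-(n+2\mu_1)\mu_1'-n'\mu_1 .
$$
The first identity shows that the first two terms of $h$ equal $\Delta d_1+2\dv((\mu_1d'-\mu_1'd)\hat y)$. Both identities then give
$$
\dv\big((\mu_1d'-\mu_1'd)\hat y\big)=\mu_1d_1'-2\mu_1^2d'+\tfrac12a^2rd-2\mu_2\mu_2'd .
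$$
Therefore
$$
h=|Z|^{-2}\dv\big(|Z|^2\nabla d_1\big)+4d\,(dd'-\mu_2\mu_2'),
$$
and $h$ vanishes outside $\Sigma$. On $\Sigma$ we have $|d_1'|+d'+\mu_2'\lesssim\mu_2\le e^{-1/a}$. Integrating by parts and using \eqref{zone},
$$
\Big|\int h|w|^2\Big|\lesssim J\int_\Sigma\big(|q||\nabla q|+\mu_2^2|q|^2\big)r^{1-N}\lesssim a^7J .
$$
The first term of \eqref{neg} is at most $-4\cD$, since $d'\ge0$ everywhere and $d'\ge d/r=\mu_2/r$ for $r\ge R_1$.

\emph{The term $I_1$.} As $\psi$ is bounded and $|\nabla k_\lambda|\lesssim\lambda$, we have $|I_1|\lesssim e^{-4/a}\lesssim a^6J$.

\emph{The term $I_2$.} It is supported in $r>R_1-1$, where we write $w=Z+\tilde w$. We have $d'+d/r\lesssim(ar)^{-1}\mu_2$. Since $r^N|Z|^2$ decreases, $|Z|\lesssim a^{K_1}(R_1/r)^{1/2}$. So the contribution of $Z$ is at most
$$
CJ\int_{R_1-1}^\infty|Z|^{p-1}\frac{dr}{ar}\lesssim a^{(p-1)K_1-1}J\le a^6J .
$$
On $\Omega=\{R_1-1<r<4/a\}$ we have $\|\tilde w\|_{H^1(\Omega)}\lesssim a^{K_1-1}$, by \eqref{boot} and $r^{N-1}(|Z|^2+Q^2)\lesssim a^{2K_1}$. By \eqref{Sob} and \eqref{Hardy}, the contribution of $\tilde w$ on $\Omega$ is at most
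$$
Ca^{-1}\|\tilde w\|_{H^1(\Omega)}^{p-1}\big\|(\mu_2/r)^{1/2}\tilde w\big\|_{H^1(\Omega)}^2\lesssim a^{-1}a^7a^{-2}(\cD+a^{14}J).
$$
For $r\ge4/a$ we have $d'+d/r\approx\mu_2/r\approx a$ and $|\nabla|\tilde w||\le|Z\nabla q|+C|\tilde w|/r$. On each dyadic annulus of this region the mass of $Z$ is $O(J/a)$, so the mass of $\tilde w$ is $O(m_*)$ by \eqref{extmass}. By \eqref{GNd} and \eqref{Hardy}, the region contributes at most $Cm_*^{(p-1)/2}(\cD+a^{14}J)$. For $m_*$ small we conclude that $|I_2|\le\cD+Ca^6J$.

\emph{The term $I_3$.} Let $\tilde g=g-\chi(ar/4)$. The functions $d-rd'$ and $\tilde g$ vanish for $r\le R_1-1$. By Lemma \ref{Zlem} and \eqref{psig},
$$
r^{-1}|d-rd'|+|\tilde g|+|r\partial_r(\chi(ar/4))|\lesssim a^{-3}\mu_2r^{-3}.
$$
Also, $\int r\tilde g'|w|^2=-\int\tilde g\,(N|w|^2+r\partial_r|w|^2)$. So \eqref{Hardy2} gives $|I_3|\lesssim|\delta|a^{-5}(\cD+J)\lesssim a^6(\cD+J)$. Adding these estimates proves the lemma.
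\end{proof}

We can now close the bootstrap and compute the evolution of the mass of the core,
$$
\mathcal M(s)=\int\chi\big(\alpha(s)r/5\big)|w|^2 .
$$

\begin{prop}\label{Step}
For $a$ small, the solution and its decomposition exist for $s\in[0,S]$, and there
\begin{equation}\label{bounds}
|\alpha-a|+\|\eps\|_{H^1(B)}+a\|\eps\|_a\lesssim\nu,\qquad\Big|\frac{\lambda_s}\lambda+\alpha\Big|+|\gamma_s-1|+|\alpha_s|=o(\nu),\qquad\int_0^S\cD\,ds\lesssim\nu^2 .
\end{equation}
Moreover,
\begin{equation}\label{flux}
\mathcal M(s)-\mathcal M(0)=-\big(2|\Sp|\,c_Q^2+o(1)\big)\,e^{-\pi/a}\,s\qquad\text{for }s\in[S/2,S].
\end{equation}
\end{prop}

\begin{proof}
On $[0,s^*]$, Lemmas \ref{Coer} and \ref{Mono} give
$$
\mathcal F(s)-\mathcal F_0+\int_0^s\cD\le C\nu^2+Ca^6JS\lesssim\nu^2 .
$$
With Lemmas \ref{Mod} and \ref{Coer}, this proves \eqref{bounds} on $[0,s^*]$. In particular $-2a\le\lambda_s/\lambda\le-a/2$. So \eqref{boot} holds with strict inequalities, and $\|\nabla u\|_{L^2}\lesssim\lambda^{-1}$ stays bounded. By continuity we may take $s^*=S$.

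Let $\varphi=\chi(\alpha r/5)$. Its derivative is $O(a)$ and is supported in $4/a\le r\le11/a$, where $\mu_2\approx1$. We have $j_w+\frac{ar}2|w|^2=|Z|^2(\mu_2|q|^2+j_q)$, so the mass identity reads
$$
\frac{d\mathcal M}{ds}=2J\int\varphi'\,r^{1-N}\big(|q|^2+\mu_2^{-1}j_q\big)+\Big(\frac{\alpha_s}\alpha-\frac{\lambda_s}\lambda-a\Big)\int r\varphi'|w|^2 .
$$
The last term is $O(a^{K-6}(\cD+J))$ by \eqref{Hardy2}. In the first one we use \eqref{Hardy} and the inequality $\big||q|^2-1\big|+|j_q|\lesssim a+a^{-1}(|q-1|^2+|\nabla q|^2)$. We obtain
$$
\frac{d\mathcal M}{ds}=-2|\Sp|\,J+O(aJ+a^{-3}\cD).
$$
Since $\int_0^S\cD\lesssim a^4JS$, \eqref{flux} follows from Corollary \ref{Match}.
\end{proof}

\section{Decay of the remainder}\label{SecDecay}

Proposition \ref{Step} loses a constant factor in the size of $\eps$ in the core, and a power of $a$ outside it. The following result recovers these losses, which will allow us to iterate. We write $\Av F=\frac1S\int_0^SF(s)\,ds$.

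\begin{prop}\label{Decay}
We have $\Av\|\eps\|_a^2=o(\nu^2)$. Consequently, for $a$ small, there is $s_1\in[S/2,S]$ at which the solution is $\alpha(s_1)$-admissible.
\end{prop}

We equip $\cX$ with the scalar product $\langle v,\phi\rangle=(Lv,\phi)$. Let $A$ be the bounded skew-adjoint operator on $\cX$ defined by $\langle Av,\phi\rangle=(iv,\phi)$. The functional $LAv-iv$ vanishes on $\cX$ and, by Lemma \ref{Lin}, on $\cN$. Therefore
\begin{equation}\label{LA}
LAv=iv\qquad\text{for all }v\in\cX .
\end{equation}
Fix $0<\kappa_0<\kappa<1$ with $\kappa_0^2>1-\|A\|^{-1}$, and set
$$
R_2=\frac{K+3}{1-\kappa}\log(1/a),\qquad\theta=\chi(r-R_2+1).
$$
For $r\ge R_2$, Lemma \ref{Zlem} gives $\mu_2/r\gtrsim Je^{2R_2}/R_2$. Since $\Av\cD\lesssim J$, estimate \eqref{Hardy2} and the decay of $P_\alpha$ imply
\begin{equation}\label{tail}
\Av\int_{r>R_2}\big(|\nabla\eps|^2+\langle ar\rangle^{-2}|\eps|^2\big)\lesssim a^{-5}e^{-2R_2}=a\,\nu^2e^{-2\kappa R_2}.
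\end{equation}
We first propagate this bound inwards. Let $\xi(r)$ be smooth, with $\xi=r$ near the origin, $\xi'>0$, and $\xi'=\exp(2\kappa r-\sqrt r)$ for $r\ge1$. Note that $\xi\approx\xi'\,r/\jr$. Set
$$
W=\jr^{-3/2}\xi'\gtrsim e^{2\kappa_0r},\qquad\mathcal E(s)=\int_{r<R_2+1}W\big(|\nabla\eps|^2+|\eps|^2\big).
$$

\begin{lemma}\label{Mor}
There is $R_0$, independent of $a$, such that $\Av\mathcal E\lesssim\Av\|\eps\|_{L^2(r<R_0)}^2+o(\nu^2)$.
\end{lemma}

\begin{proof}
We compute the derivative of $\int\theta\xi\,j_\eps$ from \eqref{epseq}. The resulting identity is valid for $H^1$ solutions. Indeed, $\eps=w-P_\alpha$, the part quadratic in $w$ is covered by \eqref{virial}, and the cross term is the pairing of $w$ with an $H^1$ function. Write $\mathcal B=e^{2\kappa R_2}\|\eps\|_{H^1(R_2<r<R_2+1)}^2$.

The Laplacian contributes $\mathcal V_{\theta\xi}(\eps)$. Let $\varpi(r)$ be smooth, zero near the origin, and equal to $\frac12(\xi''/\xi'+n)$ for $r\ge1$. Completing the square,
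$$
\mathcal V_{\theta\xi}(\eps)=\int\theta\Big(2\xi'|\partial_r\eps+\varpi\eps|^2+\frac{2\xi}r|\nabla_\perp\eps|^2+\Xi|\eps|^2\Big)+O(\mathcal B),
$$
where $\Xi=2\dv(\xi'\varpi\hat y)-2\xi'\varpi^2-\frac12\Delta\dv(\xi\hat y)$. For $r\ge1$ a direct computation gives
$$
\Xi=\frac12\xi'(\log\xi')''+\frac{(N-1)(N-3)}{2r^3}\xi=\Big(\frac18r^{-3/2}+O(r^{-3})\Big)\xi' .
$$
Hence $\mathcal V_{\theta\xi}(\eps)\ge c\,\mathcal E-C\|\eps\|_{L^2(r<R_0)}^2-C\mathcal B$ for $R_0$ large.

Let $P=P_\alpha$ and $F=f(P+\eps)-f(P)$. The nonlinear term contributes
$$
-\re\int k_\lambda r^{-b}F\,\big(2\theta\xi\,\partial_r\bar\eps+\dv(\theta\xi\hat y)\,\bar\eps\big).
$$
We integrate by parts using
$$
\re(F\partial_r\bar\eps)=\partial_r\Big(\frac{|P+\eps|^{p+1}-|P|^{p+1}}{p+1}-\re(f(P)\bar\eps)\Big)-\re\big((F-f'(P)\eps)\partial_r\bar P\big).
$$
For $r\le R_2+1$ we have $\xi|\partial_rP|\lesssim\xi'|P|$. Separating the cases $|\eps|\le|P|/2$ and $|\eps|>|P|/2$, we also have $|P||F-f'(P)\eps|\lesssim|P|^{p-1}|\eps|^2+|\eps|^{p+1}$. So the contribution is bounded by
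$$
C\int_{r<R_2+1}\xi'r^{-b}\big(Q^{p-1}|\eps|^2+|\eps|^{p+1}\big)\le\frac c4\,\mathcal E+C\|\eps\|_{L^2(r<R_0)}^2+CR_2^{3/2}\nu^{p-1}\mathcal E,
$$
after increasing $R_0$. Here we used the decay of $Q$, the compactness of $H^1\subset L^2(r^{-b}dy)$ on balls, and \eqref{Sob}.

The term $\gamma_s\eps$ does not contribute, and the dilation term is $O(aR_2^{5/2}\mathcal E)$. By \eqref{bounds} and Lemma \ref{Pa}, $|G|\le o(\nu)(1+r^{-b})\jr^CQ$. Since $\kappa<1$ and $r^{1-b}\in L^2_{\rm loc}$, the contribution of $G$ is $o(\nu)\mathcal E^{1/2}$. Altogether,
$$
\frac d{ds}\int\theta\xi\,j_\eps\ge\frac c2\,\mathcal E-C\|\eps\|_{L^2(r<R_0)}^2-C\mathcal B-o(\nu^2).
$$
We average over $[0,S]$. The left hand side gives $O(e^{2R_2}\nu^2/S)=o(\nu^2)$, and $\Av\mathcal B=o(\nu^2)$ by \eqref{tail}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Decay}]
By Lemma \ref{Mor} and \eqref{tail}, the first claim reduces to $\Av\|\eps\|_{L^2(r<R_0)}^2=o(\nu^2)$. Suppose that this fails along a sequence of admissible data with $a\to0$.

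Let $v=\theta\eps/\nu$, and let $\tilde v$ be its projection on $\cX$ along $\cN$. By \eqref{bounds}, \eqref{decomp} and Lemma \ref{Mod}, $v$ is bounded in $H^1$ and $v-\tilde v\to0$ in $\cN$, uniformly in $s$. By Lemma \ref{Mor},
\begin{equation}\label{wbound}
\Av\|e^{\kappa_0r}\tilde v\|_{L^2}^2\lesssim1 .
\end{equation}
The operators $\phi\mapsto\Av(\langle\tilde v,\phi\rangle\tilde v)$ on $\cX$ are nonnegative and have bounded trace. Along a subsequence they converge in the weak operator topology to a nonnegative operator $\mathcal T$ of finite trace. We have $\mathcal T\ne0$. Otherwise $\Av\langle\tilde v,\phi\rangle^2\to0$ for every $\phi\in\cX$, and the compactness of $\cX\subset L^2(r<R_0)$ would give $\Av\|v\|_{L^2(r<R_0)}^2\to0$.

Fix $\phi\in\cX$ and pair \eqref{epseq} with $\theta\phi/\nu$. We use \eqref{linz}, \eqref{bounds}, $aR_2\to0$ and $\|\phi\|_{H^1(r>R_2)}\to0$. This gives $\frac d{ds}(v,i\phi)=-(Lv,\phi)+o(1)$, uniformly in $s$, where $o(1)$ may now depend on $\phi$. By \eqref{LA} and Lemma \ref{Lin}, this means
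$$
\frac d{ds}\langle\tilde v,A\phi\rangle=-\langle\tilde v,\phi\rangle+o(1).
$$
For $\phi,\tilde\phi\in\cX$ we average the derivative of the bounded function $\langle\tilde v,A\phi\rangle\langle\tilde v,A\tilde\phi\rangle$. Since $S\to\infty$, we get $\langle\mathcal T\phi,A\tilde\phi\rangle+\langle\mathcal TA\phi,\tilde\phi\rangle=0$. Thus $\mathcal TA=A\mathcal T$.

Let $\cX_0$ be the eigenspace of a positive eigenvalue of $\mathcal T$. It is finite dimensional and invariant under $A$. Every $\phi\in\cX_0$ is a multiple of the weak limit of $\Av(\langle\tilde v,\phi\rangle\tilde v)$, so $e^{\kappa_0r}\phi\in L^2$ by \eqref{wbound}. The operator $A$ is skew-adjoint and, by \eqref{LA}, injective. Hence there are $\phi\in\cX_0\setminus\{0\}$ and $\omega\ge\|A\|^{-1}$ with $A^2\phi=-\omega^{-2}\phi$. For $\tilde\phi=\omega A\phi\in\cX_0$, \eqref{LA} gives
$$
L\tilde\phi=i\omega\phi,\qquad L\phi=-i\omega\tilde\phi .
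$$
The pairs $(v_+,v_-)=(\re\phi,\im\tilde\phi)$ and $(\re\tilde\phi,-\im\phi)$ satisfy the assumptions of Lemma \ref{NoFast}. So $\phi=0$, a contradiction.

Finally, choose $s_1\in[S/2,S]$ with $\|\eps(s_1)\|_a=o(\nu)$. We have $\alpha(s_1)=a+O(a^K)$ and $\lambda(s_1)\le e^{-aS/4}\lambda(0)$, so \eqref{adm} holds at $s_1$ with $\alpha(s_1)$ in place of $a$.
\end{proof}

\section{Log-log blow-up solutions}\label{SecProofs}

Fix $a_*>0$ so small that the previous results apply for $a<2a_*$. Let $\mathcal O$ be the set of functions that are $a$-admissible for some $a<a_*$. It is open, since the decomposition persists and the inequalities \eqref{adm} are strict.

We will use the following criterion for small $a$. Suppose that $\|u\|_{L^2}^2<\|Q\|_{L^2}^2+m_*$ and
\begin{equation}\label{crit}
\big\|\lambda^{N/2}e^{-i\gamma}u(\lambda\,\cdot)-P_a\big\|_a\lesssim a^{2K},\qquad\lambda+\lambda^2|E[u]|\lesssim e^{-5/a}.
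\end{equation}
Then $u\in\mathcal O$. Indeed, the orthogonality conditions in \eqref{decomp} are achieved by changing $(\log\lambda,\gamma,a)$ by $O(a^{2K})$, and the new remainder is still $O(a^{2K})$ by Lemma \ref{Pa}-(ii).

\begin{proof}[Proof of Theorem \ref{Thm3}]
Let $\lambda=e^{-5/a}/(1+|E_0|)$ and $u_0=(1+c)\lambda^{-N/2}P_a(\cdot/\lambda)$. The quantity $\lambda^2E[u_0]$ is $O(a^{2K})$ at $c=0$, and its derivative in $c$ is $-\|Q\|_{L^2}^2+o(1)$ for $|c|\le a$. So $E[u_0]=E_0$ for a unique small $c=c(a)=O(a^{2K})$, which is continuous in $a$. By \eqref{crit}, $u_0\in\mathcal O$. Its mass is continuous in $a$ and equals $\|Q\|_{L^2}^2+(\frac14+o(1))a^2\|rQ\|_{L^2}^2$, uniformly in $E_0$. The intermediate value theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
We have just seen that $\mathcal O\neq\emptyset$. Let $u_0\in\mathcal O$. Applying Propositions \ref{Step} and \ref{Decay} repeatedly, we obtain times $0=s_0<s_1<\cdots$ at which the solution is $a_j$-admissible, with $a_j=\alpha(s_j)$. This can be continued as long as $a_j<2a_*$. The functions $\lambda$, $\gamma$, $\alpha$ and $\mathcal M$ do not depend on the frozen parameter, so they have no jumps at the times $s_j$.

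Since $\mathcal M(s_j)=m(a_j)+O(a_j^K)$, Lemma \ref{Pa}-(iii) gives a unique $\bar a_j=a_j+O(a_j^{K-1})$ with $m(\bar a_j)=\mathcal M(s_j)$. By \eqref{flux},
\begin{equation}\label{discrete}
\bar a_{j+1}-\bar a_j=-(1+o(1))\,\frac{c_*}{2a_j}\,e^{-\pi/a_j}\,(s_{j+1}-s_j),
\end{equation}
where $o(1)\to0$ as $a_j\to0$. This is the reduced equation \eqref{reduced} in integrated form. It shows that $\bar a_j-\bar a_{j+1}\approx\bar a_j^{\,2K-5}$. Hence $\bar a_j$ decreases, the iteration never stops, $\bar a_j\to0$ and $s_j\to\infty$. By \eqref{bounds}, we have for all $s\ge0$
\begin{equation}\label{global}
\Big|\frac{\lambda_s}\lambda+\alpha\Big|+|\alpha_s|\lesssim\alpha^K,\qquad\|\eps\|_\alpha\lesssim\alpha^{K-1},\qquad\lambda\le e^{-3/\alpha},\qquad\sup_{s'\ge s}\alpha(s')\le2\alpha(s),
\end{equation}
and $\alpha(s)\to0$. In particular $w\to Q$ in $\dot H^1\cap L^2_{\rm loc}$, and
\begin{equation}\label{grad}
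\lambda^2\|\nabla u\|_{L^2}^2=\|\nabla Q\|_{L^2}^2+O(\alpha^2).
\end{equation}
By \eqref{global}, $\frac d{ds}\frac{\lambda^2}{2\alpha}=-\lambda^2(1+O(\alpha^{K-2}))$ and $\lambda^2/\alpha\to0$. Therefore $T=\int_0^\infty\lambda^2ds$ is finite, it is the blow-up time by \eqref{grad}, and
\begin{equation}\label{Tt}
T-t=\frac{\lambda^2}{2\alpha}\big(1+O(\alpha^{K-2})\big),\qquad\tau\sim2\log(1/\lambda).
\end{equation}
By \eqref{grad} and \eqref{Tt}, the left hand side of \eqref{law} equals $\pi/\alpha+O(\alpha)$.

It remains to compute $\alpha$. Let $\Phi(a)=a^4e^{\pi/a}$, whose derivative is $-(\pi+o(1))a^2e^{\pi/a}$. From \eqref{discrete} and \eqref{global},
$$
\Phi(\bar a_{j+1})-\Phi(\bar a_j)\sim\frac{\pi c_*}2\,a_j(s_{j+1}-s_j)\sim\frac{\pi c_*}2\log\frac{\lambda(s_j)}{\lambda(s_{j+1})}.
$$
Summing in $j$, we get $\Phi(\bar a_j)\sim\frac{\pi c_*}2\log(1/\lambda(s_j))$. On $[s_j,s_{j+1}]$ the function $\lambda$ is monotone and $\Phi(\alpha)\sim\Phi(\bar a_j)\sim\Phi(\bar a_{j+1})$. Hence $\Phi(\alpha)\sim\frac{\pi c_*}4\tau$ as $t\uparrow T$, that is,
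$$
\frac\pi\alpha=\log\tau+4\log\frac\pi\alpha+\log\frac{c_*}{4\pi^3}+o(1).
$$
This implies $\pi/\alpha\sim\log\tau$, so that $\log(\pi/\alpha)=\log\log\tau+o(1)$. Inserting the value of $c_*$ from \eqref{reduced}, we obtain \eqref{law}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
By \eqref{law}, $\|\nabla u\|_{L^2}$ is integrable on $[0,T)$. The mass identity then shows that $|u(t)|^2$ converges weakly to a measure $\mu_T$. By \eqref{global}, $R(t)=5\lambda/\alpha$ decreases to zero. For $t'\ge t$ the rescaled profile vanishes on $|x|\ge R(t)$, so the $L^2$ norm of $\nabla u(t')$ on this set is $O(\alpha(t')^{K-1}/\lambda(t'))$. The mass identity with the fixed weight $\chi(|x|/R(t))$ gives
$$
\Big|\int\chi\big(|x|/R(t)\big)\,d\mu_T-\mathcal M\Big|\lesssim\frac1{R(t)}\int_s^\infty\alpha^{K-1}\lambda\,ds'\lesssim\frac{\alpha^{K-2}\lambda}{R(t)}\lesssim\alpha^{K-1}.
$$
On the other hand, $\mathcal M=\|Q\|_{L^2}^2+(\frac14+o(1))\alpha^2\|rQ\|_{L^2}^2$ and $\pi/\alpha\sim\log|\log R(t)|$. The result follows from $\chi(2|x|/R)\le\mathbf 1_{|x|\le R}\le\chi(|x|/R)$.
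\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm4}]
Item (i) has been proved along with the case $b>0$. For (ii) we use the following consequence of \cite{MR04,MR06}, recorded in Colliander-Rapha\"el \cite[Section 2]{CR09}. The solution blows up in finite time, and along a sequence of times tending to $T$ we have $\lambda^{N/2}e^{-i\gamma}u(t,\lambda\,\cdot)=\tilde P_a+\tilde\eps$, where, for some $c>0$,
$$
a\to0,\qquad\lambda\le\exp(-e^{c/a}),\qquad\int|\nabla\tilde\eps|^2+e^{-r}|\tilde\eps|^2\le e^{-c/a}.
$$
The translation parameter vanishes because $u$ is even. The profile is such that $e^{iar^2/4}\tilde P_a$ is real and radial, $e^{cr}(\tilde P_a-Q)\to0$ in $C^2$, and $\Delta\tilde P_a-\tilde P_a+ia\Lambda\tilde P_a+f(\tilde P_a)=O(e^{-c/a})$ in $L^2$.

By Lemma \ref{Pa}, the real radial function $z=e^{iar^2/4}(\chi(a^{1/3}r)\tilde P_a-P_a)$ solves $(L_++V_a)z=O(a^{2K})$ in $L^2$, with $\|V_a\|_{L^\infty}\to0$. Lemma \ref{Lin} then gives $\|\tilde P_a-P_a\|_{H^1}\lesssim a^{2K}$. Let $R=a^{-2K-1}$. By Poincar\'e's inequality, $\int_{r<R}|\tilde\eps|^2\lesssim R^{N+2}e^{-c/a}$. By mass conservation, $\int_{r>R}\langle ar\rangle^{-2}|\tilde\eps|^2\lesssim a^{4K}$. Thus \eqref{crit} holds and $u(t)\in\mathcal O$ for some $t<T$. Item (i) now gives \eqref{law}.
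\end{proof}

\end{document}
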